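\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\IH}{IH}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Unimodality of Face Numbers of Polytopes up to Dimension Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $f$-vector of a convex polytope is known to be unimodal in dimension at most five, and there are counterexamples from dimension eight on. We settle the two remaining dimensions by showing that unimodality holds in both. The main point is the inequality $2f_3\geq f_2+f_4$ for arbitrary $7$-polytopes, in which the constant $2$ cannot be lowered. The proof applies the Hard Lefschetz Theorem for combinatorial intersection cohomology to a polytope, to its polar, and to the edge figures of both, and combines the resulting estimates in a single self-dual chain complex.
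\end{abstract}

\footnotetext[1]{AMS Subject Classification: Primary 52B05, Secondary 14F43, 52B11, 52C25. Keywords: $f$-vector, unimodality, Hard Lefschetz Theorem, Minkowski weight.}

\maketitle

\section{Introduction}

Let $P$ be a convex polytope of dimension $d$ and let $f_i$ be the number of its $i$-dimensional faces. The $f$-vector $(f_0,\dots,f_{d-1})$ is {\em unimodal} if, for some $p$,
\[
f_0\leq \cdots\leq f_p\geq \cdots\geq f_{d-1}.
\]
Whether this is always so was asked by Motzkin in the late 1950s and again by Welsh; see \cite{bjorner,eckhoff} and \cite[\S 8.6]{ziegler} for the history. For simplicial polytopes the $g$-theorem leads to a complete answer, due to Bj\"orner, Lee and Eckhoff: unimodality holds for $d\leq 19$ and fails for $d=20$ \cite{billera-lee,bjorner,eckhoff}.

For arbitrary polytopes it fails much sooner. Eckhoff found a counterexample with $d=8$ by gluing a cyclic polytope to its polar \cite{eckhoff,ziegler}. In the other direction, the case $d\leq 4$ is elementary and the case $d=5$ follows from Kalai's inequality
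\begin{equation}\label{kalai}
3f_2\ \geq\ 2f_1+2f_3 ;
\end{equation}
see \cite{kalai,werner,eckhoff}. This leaves $d=6$ and $d=7$. Werner \cite{werner} observed that the linear inequalities for flag numbers then available decide neither case. More recently, Hinman \cite{hinman} proved the weaker property $f_i\geq\min(f_0,f_{d-1})$ in all dimensions, answering a question of B\'ar\'any. Our aim is to close the gap.

\begin{theorem}[{\bf Unimodality}]\label{main}
All $d$-polytopes have unimodal $f$-vectors if and only if $d\leq 7$.
\end{theorem}

The substance of this statement lies in the following analogue of (\ref{kalai}).

\begin{theorem}[{\bf The middle inequality}]\label{seven}
Every $7$-polytope satisfies
\begin{equation}\label{middle}
2f_3\ \geq\ f_2+f_4 .
\end{equation}
\end{theorem}

Dimension seven is a borderline case. As the number of vertices grows, the $f$-vector of the cyclic $7$-polytope becomes proportional to $(0,0,1,5,9,7,2)$. Hence (\ref{middle}) is asymptotically sharp both for cyclic polytopes and for their polars, and Eckhoff's construction produces the profile
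\[
(2,7,10,10,10,7,2).
\]
A proof can therefore lose nothing on either of these two very different families.

We work with weights on the faces of $P$ which are in equilibrium after a generic projection. Scalar weights of this kind are the stresses of Lee \cite{lee} and the Minkowski weights of McMullen \cite{mcmullen} and Fulton--Sturmfels \cite{fs}. They are controlled by Karu's Hard Lefschetz Theorem \cite{karu}, and they suffice for dimension six. In dimension seven we also use weights whose value on a face is a $2$-form on that face. Evaluating the forms on an edge gives a scalar weight on the edge figure, where the Lefschetz theorem applies again. These weights belong to a chain complex which, under polarity, is exchanged with its dual. The estimates for $P$ and for its polar then concern two consecutive differentials, and can be added.

In \S 2 we introduce the weights and the complexes and establish their linear algebra. In \S 3 we recall what is needed from combinatorial intersection cohomology and derive the Lefschetz property for weights. Theorems \ref{main} and \ref{seven} are proved in \S 4. No rationality assumption is made.

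\section{Weights on the faces of a cone}

Put $n=d+1$ and $V=\R^n$, and let $C\subset V$ be the cone over $P$. A {\em $k$-cone} is a face of $C$ of dimension $k$. There are $c_k=f_{k-1}$ of them, with $c_0=c_n=1$. For a face $G$ we write $\spn G$ for its linear span, $G^\vee$ for the dual space of $\spn G$, and $G^\perp\subset V^*$ for its annihilator. The dual cone $C^*\subset V^*$ is the cone over a polar polytope $P^*$, and its faces are the $G^\circ=C^*\cap G^\perp$. A number attached to $P^*$ will be marked with an asterisk.

Choose generators of the rays of $C$, and let $K\subset \R$ be the field generated by their coordinates. For each $k$-cone $G$ fix a non-zero element $e_G\in\Lambda^k\spn G$ defined over $K$. If $E$ is a facet of $G$, there is a unique vector $\nu_{G,E}\in\spn G/\spn E$ which points into $G$ and satisfies
\begin{equation}\label{normal}
\nu_{G,E}\wedge e_E\ =\ \varepsilon(G,E)\,e_G\ ;\quad \varepsilon(G,E)=\pm1 .
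\end{equation}
If $R$ is a face of $G$ of codimension two and $E,E'$ are the faces between them, then
\begin{equation}\label{diamond}
\nu_{G,E}\wedge\nu_{E,R}+\nu_{G,E'}\wedge\nu_{E',R}\ =\ 0\quad\text{in }\Lambda^2(V/\spn R),
\end{equation}
since the two terms have the same volume and opposite orientations.

The signs $\varepsilon(G,E)$ are the incidence numbers of the augmented cellular chain complex of $P$. For $a,b\geq 0$ we twist this complex by setting
\[
C_k^{a,b}\ =\ \bigoplus_{\dim G=k}\Lambda^aG^\vee\otimes\Lambda^bG^\perp .
\]
The component from $G$ to $E$ of $\partial_k^{a,b}\colon C_k^{a,b}\to C_{k-1}^{a,b}$ is $\varepsilon(G,E)$ times the tensor product of restriction and inclusion. Since $(G^\circ)^\vee=V/\spn G$ and $(G^\circ)^\perp=\spn G$, the dual of $C^{a,b}(P)$ is $C^{b,a}(P^*)$, up to the choice of orientations. Therefore
\begin{equation}\label{duality}
\rank\partial_k^{a,b}(P)\ =\ \rank\partial_{n+1-k}^{b,a}(P^*).
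\end{equation}
The complex $C^{0,0}$ is exact. Writing $z_k=\dim\ker\partial_k^{0,0}$, we have
\begin{equation}\label{cz}
c_k=z_k+z_{k-1}\ ;\quad z_k^*=z_{d-k}.
\end{equation}

\begin{definition}\label{weight}
A {\em $k$-weight of type $a$} assigns to each $k$-cone $G$ an element $\omega(G)\in\Lambda^aG^\vee$. Its {\em load} at a $(k-1)$-cone $E$ is
\[
\lambda_\omega(E)\ =\ \sum_{G\supset E}\omega(G)|_E\otimes\nu_{G,E}\ \in\ \Lambda^aE^\vee\otimes (V/\spn E).
\]
For a subspace $L\subset V$, we denote by $S_k^a(L)$ the space of those $\omega$ whose load at every $E$ lies in the image of $\Lambda^aE^\vee\otimes L$. The superscript is omitted when $a=0$.
\end{definition}

Suppose that $L\cap\spn E=0$ for all $(k-1)$-cones $E$. The loads of $\omega\in S_k^a(L)$ may then be regarded as elements of $\Lambda^aE^\vee\otimes L$. Contracting them with $\alpha\in L^*$ gives a $(k-1)$-weight $D_\alpha\omega$ of type $a$. For simplicial complexes and $a=0$, these are the derivatives of stresses studied in \cite{lee}.

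\begin{lemma}\label{derivative}
The operator $D_\alpha$ maps $S^a_k(L)$ to $S^a_{k-1}(L)$, and its kernel is $S_k^a(\ker\alpha)$. Moreover, $D_\alpha D_\beta=D_\beta D_\alpha$.
\end{lemma}

\begin{proof}
The description of the kernel is immediate. Let $b_1,\dots,b_j$ be a basis of $L$ and let $D_1,\dots,D_j$ correspond to the dual basis. For a $(k-2)$-cone $R$, relation (\ref{diamond}) gives
\[
0\ =\ \sum_{E\supset R}\lambda_\omega(E)|_R\wedge\nu_{E,R}\ =\ \sum_{i=1}^j b_i\wedge\lambda_{D_i\omega}(R).
\]
The $b_i$ are independent modulo $\spn R$. By Cartan's lemma, $\lambda_{D_i\omega}(R)=\sum_l u_{il}\otimes b_l$ with $u_{il}=u_{li}$ in $\Lambda^aR^\vee$. This proves the other two assertions.
\end{proof}

Call a basis $b_1,\dots,b_n$ of $V$ {\em generic} if its $n^2$ coordinates are algebraically independent over $K$. Generic bases are dense, and the dual of a generic basis is generic. We fix one, put $L_j=\spn{b_1,\dots,b_j}$, and let $D_i$ be the operator given by the $i$-th coordinate function. Then $L_{n-k}$ is complementary to the span of every $k$-cone. For $j\leq n-k$ we define
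\begin{align*}
s^a(k,j)&=\dim S_k^a(L_j),\\
r^a(k,j)&=\rank\bigl(D_j \text{ on } S_k^a(L_j)\bigr)&&(j\geq 1),\\
t^a(k,j)&=\rank\bigl(D_jD_{j-1} \text{ on } S_k^a(L_j)\bigr)&&(j\geq 2).
\end{align*}
Any two generic bases correspond under a $K$-isomorphism of the fields they generate. Consequently these numbers, and all other ranks considered below, do not depend on the basis. In particular, they are unchanged if the basis is transformed by an element of ${\rm GL}_n(\Q)$. By Lemma~\ref{derivative},
\begin{equation}\label{step}
s^a(k,j)-s^a(k,j-1)\ =\ r^a(k,j)\ \leq\ s^a(k-1,j).
\end{equation}

Given $\beta\in\Lambda^{n-k}V$, write $[G,\beta]=\det(e_G\wedge\beta)$, and associate to a $k$-weight $\omega$ the chain $\omega_\beta\in C_k^{a,0}$ with components $[G,\beta]\,\omega(G)$. By (\ref{normal}),
\begin{equation}\label{chain}
(\partial\omega_\beta)(E)\ =\ \det\bigl(\lambda_\omega(E)\wedge e_E\wedge\beta\bigr).
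\end{equation}
For $\beta=b_1\wedge\cdots\wedge b_{n-k}$ no $[G,\beta]$ vanishes, and $\omega\mapsto\omega_\beta$ gives
\begin{equation}\label{cycles}
S_k^a(L_{n-k})\ \cong\ \ker\partial_k^{a,0}\ ;\quad\text{in particular,}\quad s(k,n-k)=z_k .
\end{equation}

The next two lemmas use generic coordinates in the manner of algebraic shifting \cite{bk}.

\begin{lemma}\label{convex}
Let $k\geq2$ and $2\leq j\leq n-k$. For all $\alpha,\beta\in L_j^*$, the rank of $D_\alpha D_\beta$ on $S^a_k(L_j)$ is at most $t^a(k,j)$. Furthermore,
\[
r^a(k,j)-r^a(k,j-1)\ \geq\ t^a(k,j)\ \geq\ 0 .
\]
\end{lemma}

\begin{proof}
If $\alpha$ and $\beta$ are independent and have rational coordinates, a rational change of the basis of $L_j$ shows that $D_\alpha D_\beta$ has rank $t^a(k,j)$. Such pairs are dense, and the rank cannot increase in a limit.

Exchanging $b_{j-1}$ and $b_j$, we see that $D_{j-1}S_k^a(L_j)$ has dimension $r^a(k,j)$. It contains $D_{j-1}S_k^a(L_{j-1})$, which has dimension $r^a(k,j-1)$. This subspace lies in $S^a_{k-1}(L_{j-1})$ and so is annihilated by $D_j$. The inequality follows.
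\end{proof}

\begin{lemma}\label{kernel}
If $m=n-k-b\geq1$, then
\[
\dim\ker\partial_k^{a,b}\ \leq\ \sum_{j=m}^{n-k}\binom{j-1}{m-1}\,s^a(k,j).
\]
\end{lemma}

\begin{proof}
Identify $\Lambda^m(V/\spn G)$ with $\Lambda^bG^\perp$ by contracting $\eta\wedge e_G$ with the determinant. An element of $C_k^{a,b}$ is then uniquely written as $\sum_I\omega_I\otimes b_I$, where $I$ runs over the $m$-subsets of $\{1,\dots,n-k\}$, $b_I=\bigwedge_{i\in I}b_i$, and the $\omega_I$ are $k$-weights of type $a$. By (\ref{normal}), its boundary at $E$ is $\sum_I b_I\wedge\lambda_{\omega_I}(E)$. We expand this in the basis $b_1,\dots,b_{n-k+1}$ of $V/\spn E$.

Filter the kernel by the subspaces on which $\omega_I=0$ whenever $\max I>j$. Take an element of the $j$-th subspace, a set $I$ with $\max I=j$, and an index $p>j$. The coefficient of $b_I\wedge b_p$ in the boundary is the $p$-th coordinate of $\lambda_{\omega_I}(E)$. Hence $\omega_I\in S_k^a(L_j)$, and the $j$-th graded piece embeds in a sum of $\binom{j-1}{m-1}$ copies of this space.
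\end{proof}

\section{Intersection cohomology and the Lefschetz property for weights}

Let $o$ be an interior point of $C$ and write $V=N\oplus\R o$. The proper faces of $C$ project to a complete fan $\Sigma$ in the $d$-dimensional space $N$. The boundary of $C$ is the graph of a strictly convex conewise linear function $\ell$ on $\Sigma$. Let $R$ be the ring of polynomial functions on $N$, with linear forms in degree one. For a graded $R$-module $M$ put $\overline M=M/R_+M$.

We shall use the following facts about the minimal extension sheaf $\LL$ on $\Sigma$ and the intersection cohomology $\IH=\overline{\LL(\Sigma)}$. For a sheaf $\GG$, the module of sections over a cone $\sigma$ which vanish on its boundary is denoted by $\GG(\sigma,\partial\sigma)$.

\begin{enumerate}
\item ({\em Decomposition} \cite{bbfk,bl}.) Let $\hat\Sigma$ be a simplicial subdivision of $\Sigma$, and let $\FF$ be the sheaf on $\Sigma$ of continuous functions which are polynomial on the cones of $\hat\Sigma$. Then $\FF$ is flabby, and $\FF\cong\LL\oplus\GG$ as sheaves of graded modules over the conewise polynomial functions on $\Sigma$, with $\GG$ vanishing on the zero cone.
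\item ({\em Local duality} \cite{bbfk}.) For each cone $\sigma$, the space $\overline{\LL(\sigma,\partial\sigma)}$ is one-dimensional in degree $\dim\sigma$.
\item ({\em Hard Lefschetz} \cite{karu}.) For $d\leq 2k\leq 2d$, multiplication by $\ell^{2k-d}$ is an isomorphism from $\IH^{d-k}$ to $\IH^k$.
\end{enumerate}

For a rational polytope, the next result reflects the fact that the pure part of the cohomology of a projective variety embeds in its intersection cohomology. This principle was applied to Schubert varieties by Bj\"orner and Ekedahl \cite{be}; see also \cite{kv} for Lefschetz maps on singular toric varieties. We include a proof that covers all polytopes.

\begin{theorem}\label{lefschetz}
Let $D=D_\alpha$, where $\alpha(o)=1$. For $d\leq 2k\leq 2d$ the map
\[
D^{2k-d}\colon S_k(\R o)\to S_{d-k}(\R o)
\]
is injective.
\end{theorem}

\begin{proof}
We regard the cones of $\hat\Sigma$ as lying in the boundary of $C$. Let $v_i$ be generators of its rays, and let $x_i$ be the conewise linear functions with $x_i(v_l)=\delta_{il}$. For a cone $\tau$ of $\hat\Sigma$ put $x_\tau=\prod_{i\in\tau}x_i$ and $v_\tau=\bigwedge_{i\in\tau}v_i$. The ring $\FF(\Sigma)$ is the Stanley--Reisner ring of $\hat\Sigma$. Its quotient $H=\overline{\FF(\Sigma)}$ has the standard presentation (cf. \cite{fs,lee}) in which $H^j$ is generated by the $x_\tau$ with $\dim\tau=j$, subject to the relations
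\begin{equation}\label{relations}
\sum_{i\notin\rho}\theta(v_i)\,x_{\rho\cup i}=0\ ;\quad \dim\rho=j-1,\quad\theta\in\rho^\perp,\quad\theta(o)=0 .
\end{equation}
Any monomial is equal in $H$ to a combination of elements $x_\tau$ with $\tau$ containing its support.

For $\omega\in S_j(\R o)$ define $\tilde\omega(x_\tau)=\omega(G)/|v_\tau/e_G|$ if $\tau$ lies in a $j$-cone $G$ of $C$, and $\tilde\omega(x_\tau)=0$ otherwise. We claim that, for $\dim\rho=j-1$,
\begin{equation}\label{balance}
\sum_{i\notin\rho}\tilde\omega(x_{\rho\cup i})\,v_i\ \equiv\ \widetilde{D\omega}(x_\rho)\,o \pmod{\spn\rho}.
\end{equation}
Consider the smallest face of $C$ containing $\rho$. If its dimension exceeds $j$, both sides vanish. If its dimension is $j$, the right side vanishes and the left side consists of two terms which cancel. If it is a $(j-1)$-cone $E$, both sides equal $\lambda_\omega(E)/|v_\rho/e_E|$. This proves the claim. Applying the elements of $\rho^\perp$ to (\ref{balance}), we find that $\tilde\omega$ respects (\ref{relations}), and that the resulting functional on $H^j$ satisfies
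\[
\tilde\omega(\ell\,h)\ =\ \widetilde{D\omega}(h)\ ;\quad h\in H^{j-1}.
\]

Next we show that, for $\omega\in S_k(\R o)$, the functional $\tilde\omega$ vanishes on the second summand of $H^k=\IH^k\oplus\overline{\GG(\Sigma)}{}^k$. Let $\sigma\in\Sigma$. The space $\overline{\FF(\sigma,\partial\sigma)}$ is spanned by the $x_\tau$ with $\tau$ interior to $\sigma$. It is zero above degree $\dim\sigma$. In that degree it has dimension at most one, by the relations (\ref{relations}) at the interior walls. Local duality then shows that $\GG(\sigma,\partial\sigma)$ is generated in degrees less than $\dim\sigma$. Let $\Sigma^{\leq k}$ be the subfan of cones of dimension at most $k$. Since $\GG$ is flabby, $\GG(\Sigma^{\leq k})$ is filtered by the modules $\GG(\sigma,\partial\sigma)$ with $\dim\sigma\leq k$, and so it is generated in degrees less than $k$. By flabbiness again, every class in $\overline{\GG(\Sigma)}{}^k$ is represented by a function which vanishes on $\Sigma^{\leq k}$. Such a function is a sum of monomials whose supports lie in no $k$-cone of $C$, and these are annihilated by $\tilde\omega$.

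Suppose now that $D^{2k-d}\omega=0$. Then $\tilde\omega$ also vanishes on $\ell^{2k-d}\IH^{d-k}=\IH^k$. Hence $\tilde\omega=0$ and $\omega=0$.
\end{proof}

There are generic bases with $b_1$ in the interior of $C$. Thus, for every generic basis, $D_1^{2k-d}$ is injective on $S_k(L_1)$. Passing to edge figures, we also obtain information on weights of type two.

\begin{corollary}\label{vanishing}
Let $k\leq d$. If $2k>d$ then $S_k(0)=0$. If $2k>d+2$ then $S^2_k(0)=0$.
\end{corollary}

\begin{proof}
The first statement holds because $S_k(0)$ is the kernel of $D_1$ on $S_k(L_1)$.

Let $\omega\in S_k^2(0)$ and let $A$ be a $2$-cone. The image of $C$ in $V/\spn A$ is the cone over a $(d-2)$-polytope, and its faces correspond to the faces $G\supset A$. With the volume elements $e_G/e_A$, it has the same vectors $\nu_{G,E}$ as $C$. The numbers $\omega(G)(e_A)$ therefore form a $(k-2)$-weight of type $0$ on this cone, all of whose loads vanish. Since $2(k-2)>d-2$, they are zero by the first statement.

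So $\omega(G)$ vanishes on $e_A$ for every $2$-cone $A\subset G$. If $v$ generates a ray of $G$, the $2$-cones of $G$ through $v$ span $\spn G$. Hence $\omega(G)$ vanishes on $v\wedge\spn G$. As the vectors $v$ span $\spn G$, we conclude that $\omega(G)=0$.
\end{proof}

\noindent
{\bf Example (Kalai's inequality.)} Let $d=5$. The complex $C^{2,2}$ has three terms, of dimensions $6c_4$, $9c_3$ and $6c_2$. The kernel of its first differential is $S_4^2(0)=0$. By (\ref{duality}), the same fact for $P^*$ says that the second differential is surjective. Thus $9c_3\geq 6c_4+6c_2$, which is (\ref{kalai}). For $d=7$ the corresponding differentials need not have maximal rank, and our task will be to estimate their ranks.

\section{Face numbers in dimensions six and seven}

We first deal with the ends of the $f$-vector, where scalar weights are enough.

\begin{lemma}\label{ends}
If $d\geq 6$, then $f_{d-2}\leq f_{d-3}$ and $f_1\leq f_2$.
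\end{lemma}

\begin{proof}
By Theorem~\ref{lefschetz}, $D_1$ is injective on $S_{d-1}(L_1)$ and $D_1^2$ is injective on $S_{d-2}(L_1)$. Together with Lemma~\ref{convex}, this gives
\[
s(d-1,1)\ \leq\ s(d-2,1)\ \leq\ r(d-3,1)\ \leq\ r(d-3,3)\ \leq\ r(d-3,4).
\]
Using (\ref{cycles}) and (\ref{step}) we obtain
\begin{align*}
z_{d-1}=s(d-1,2)\ &\leq\ s(d-1,1)+s(d-2,1)+s(d-3,2)\\
&\leq\ r(d-3,4)+r(d-3,3)+s(d-3,2)\ =\ z_{d-3}.
\end{align*}
By (\ref{cz}), $c_{d-1}\leq c_{d-2}$. The second inequality is the first one for $P^*$.
\end{proof}

In the next three lemmas $d=7$ and $n=8$. We abbreviate
\[
a_j=r(4,j)\quad(1\leq j\leq 4)\ ;\qquad t_j=t(5,j)\quad (j=2,3).
\]
By Corollary~\ref{vanishing}, $S_4(0)=0$ and $S_5^2(0)=0$.

\begin{lemma}\label{top}
We have $\ 4z_5\leq 6a_3+2a_2+6t_3+6t_2$.
\end{lemma}

\begin{proof}
Since $D_{j-1}S_5(L_j)\subset S_4(L_j)$, we have $t_j\leq a_j$. It is therefore enough to show that
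\[
z_5\ =\ r(5,3)+s(5,2)\ \leq\ 3t_3+2t_2 .
\]
The space $D_3S_5(L_3)\subset S_4(L_3)$ has dimension $r(5,3)$. On it the operators $D_1,D_2,D_3$ have no common kernel, because $S_4(0)=0$. Each has rank at most $t_3$ there, by Lemma~\ref{convex}. So $r(5,3)\leq 3t_3$.

On $S_5(L_2)$ consider the operators
\[
A=D_1D_2\ ;\quad B_\delta=(D_2-\delta D_1)(D_2+\delta D_1),\quad\delta>0 .
\]
Both have rank at most $t_2$. We shall have $s(5,2)\leq 2t_2$ if their common kernel is zero for some $\delta$. Suppose that it never is. The identity $\delta^2D_1^3=D_2A-D_1B_\delta$ shows that $D_1^3$ vanishes on the common kernel. Taking a limit of unit vectors as $\delta\to 0$, we find $\omega\neq0$ in $S_5(L_2)$ with
\[
D_1D_2\,\omega\ =\ D_2^2\,\omega\ =\ 0\ ;\quad D_1^3\,\omega\ =\ 0 .
\]
Then $D_2\omega\in S_4(0)=0$, so that $\omega\in S_5(L_1)$. This contradicts Theorem~\ref{lefschetz}.
\end{proof}

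For a space $T$ of $3$-weights of type $0$, let $T\cdot\Lambda^2V^*$ denote the span of the type $2$ weights $E\mapsto u(E)\,\xi|_E$, with $u\in T$ and $\xi\in\Lambda^2V^*$. The following lemma bounds its dimension in terms of invariants of the {\em polar} polytope. Set
\[
\kappa\ =\ 3a_4^*-2a_3^*-a_2^* .
\]

\begin{lemma}\label{growth}
If $T\subset D_iS_4(L_4)$ for some $i\leq 4$, then
\[
\dim\,(T\cdot\Lambda^2V^*)\ \geq\ 6\dim T-\kappa .
\]
\end{lemma}

\begin{proof}
After permuting $b_1,\dots,b_4$ we may assume that $i=4$. Put $I=D_4S_4(L_4)$. For $0\leq p\leq 4$ let $\beta_p=b_1\wedge b_2\wedge b_3\wedge b_{4+p}$, and for $1\leq p\leq4$ define a nowhere vanishing function on the $3$-cones by
\[
\varphi_p(E)\ =\ \det(e_E\wedge\beta_0\wedge b_{4+p}).
\]
We claim that the numbers $\mu_q=\dim(\varphi_1I+\cdots+\varphi_qI)$ are given by
\begin{equation}\label{mu}
\mu_q\ =\ s^*(4,4)-s^*(4,4-q).
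\end{equation}

Let $U_p=\{\omega_{\beta_p}:\omega\in S_4(L_4)\}\subset C_4^{0,0}$ and $U=U_0+\cdots+U_q$. By (\ref{cycles}), $U_0$ is the space of cycles. By (\ref{chain}), $\partial\omega_{\beta_p}=\varphi_p\,D_4\omega$ for $p\geq1$. Hence
\[
\mu_q\ =\ \dim U-z_4\ =\ z_3-\dim U^\perp ,
\]
where $U^\perp$ is the space of cochains vanishing on $U$. Write an arbitrary cochain as $G\mapsto\gamma(G)[G,\beta_0]$. It vanishes on $U_p$ exactly when the cochain $G\mapsto\gamma(G)[G,\beta_p]$ vanishes on all cycles, or equivalently on all boundaries. This means that for every $5$-cone $F$,
\begin{equation}\label{coload}
\det(\psi_F\wedge\beta_p)=0\ ,\quad\text{where}\quad\psi_F=\sum_{G\subset F}\varepsilon(F,G)\,\gamma(G)\,e_G .
\end{equation}
Identify $\Lambda^4\spn F$ with $F^\vee=V^*/F^\perp$ by the rule $v\wedge\psi=\psi(v)\,e_F$. Give the faces of $C^*$ the volume elements obtained by contracting the $e_G$ with the determinant. Then $\varepsilon(F,G)e_G$ becomes $\nu_{G^\circ,F^\circ}$, and $\psi_F$ is the load at $F^\circ$ of $\gamma$, viewed as a $4$-weight on $C^*$. Let $h_p$ be the projection of $b_{4+p}$ to $\spn F$ along $L_3$. Condition (\ref{coload}) says that $\psi_F(h_p)=0$. The vectors $h_0,\dots,h_q$ span $\spn F\cap L_{4+q}$, and a linear form on $\spn F$ vanishes on this intersection if and only if it is the restriction of an element of $L_{4+q}^\perp$. Now $L_{4+q}^\perp$ is spanned by $4-q$ members of a generic basis of $V^*$. Therefore $\dim U^\perp=s^*(4,4-q)$. Since $z_3=z_4^*=s^*(4,4)$, this proves (\ref{mu}). In particular,
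\[
\dim I=\mu_1=a_4^*\ ;\quad \mu_2=a_4^*+a_3^*\ ;\quad \mu_3=a_4^*+a_3^*+a_2^* .
\]

Let $\theta_1,\dots,\theta_4$ be the basis of $L_4^\perp$ dual to $b_5,\dots,b_8$. For each $3$-cone $E$, the restriction map $L_4^\perp\to E^\vee$ is onto, with kernel spanned by $\varphi(E)=\sum_p\varphi_p(E)\theta_p$. So an element
\[
u=\sum_{p<q}u_{pq}\otimes\theta_p\wedge\theta_q\ \in\ I\otimes\Lambda^2L_4^\perp
\]
defines the zero weight if and only if $u(E)\wedge\varphi(E)=0$ for all $E$. Among these equations are
\begin{align*}
\varphi_3u_{12}-\varphi_2u_{13}+\varphi_1u_{23}&=0,\\
\varphi_4u_{12}-\varphi_2u_{14}+\varphi_1u_{24}&=0,\\
\varphi_4u_{13}-\varphi_3u_{14}+\varphi_1u_{34}&=0.
\end{align*}
This system is block triangular in the groups of unknowns $(u_{12},u_{13},u_{23})$, $(u_{14},u_{24})$ and $u_{34}$, and its diagonal blocks have ranks $\mu_3$, $\mu_2$ and $\mu_1$. The elements $u$ defining the zero weight thus form a space of dimension at most
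\[
6\mu_1-(\mu_1+\mu_2+\mu_3)\ =\ \kappa .
\]
The lemma follows by restricting to $T\otimes\Lambda^2L_4^\perp$.
\end{proof}

These facts combine to give the required estimate for the complex $C^{2,2}$.

\begin{lemma}\label{rank}
We have $\ \rank\partial_5^{2,2}\geq 10c_5+12z_4+6a_3^*+2a_2^*+6t_3+6t_2$.
\end{lemma}

\begin{proof}
Write $\sigma_j=s^2(5,j)$ and $\rho_j=r^2(5,j)$. Since $S_5^2(0)=0$, we have $\sigma_j=\rho_1+\cdots+\rho_j$. The space $C_5^{2,2}$ has dimension $30c_5$, so Lemma~\ref{kernel} with $m=1$ gives
\begin{equation}\label{first}
\rank\partial_5^{2,2}\ \geq\ 30c_5-\sigma_1-\sigma_2-\sigma_3\ =\ 10c_5+2(10c_5-\sigma_3)+(\rho_3-\rho_1).
\end{equation}
We estimate the two expressions in parentheses.

By (\ref{cycles}) and (\ref{duality}), $10c_5-\sigma_3=\rank\partial_5^{2,0}(P)=\rank\partial_4^{0,2}(P^*)$. Applying Lemma~\ref{kernel} to $P^*$ with $m=2$, and recalling that $s^*(4,4)=z_3=c_4-z_4$, we get
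\begin{equation}\label{second}
\begin{aligned}
10c_5-\sigma_3\ &\geq\ 6c_4-s^*(4,2)-2s^*(4,3)-3s^*(4,4)\\
&=\ 6z_4+3a_4^*+a_3^* .
\end{aligned}
\end{equation}

For $j=2,3$ let $T_j=D_jD_{j-1}S_5(L_j)$. This space has dimension $t_j$, and by Lemma~\ref{derivative} it lies in $D_2S_4(L_4)$. Multiplication by an element of $\Lambda^2V^*$ takes $S_k(L_j)$ to $S_k^2(L_j)$ and commutes with the operators $D_i$. Hence $D_jD_{j-1}S_5^2(L_j)$ contains $T_j\cdot\Lambda^2V^*$. Lemmas \ref{convex} and \ref{growth} now yield $\rho_j-\rho_{j-1}\geq t^2(5,j)\geq 6t_j-\kappa$. Thus
\begin{equation}\label{third}
\rho_3-\rho_1\ \geq\ 6t_3+6t_2-6a_4^*+4a_3^*+2a_2^* .
\end{equation}
It remains to substitute (\ref{second}) and (\ref{third}) into (\ref{first}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{seven}]
The space $C_4^{2,2}$ has dimension $36c_4$. Since $C^{2,2}$ is a complex, (\ref{duality}) gives
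\[
36c_4\ \geq\ \rank\partial_5^{2,2}(P)+\rank\partial_4^{2,2}(P)\ =\ \rank\partial_5^{2,2}(P)+\rank\partial_5^{2,2}(P^*).
\]
Apply Lemma~\ref{rank} to $P$ and to $P^*$, noting that $c_5^*=c_3$ and $z_4+z_4^*=c_4$. After regrouping the terms,
\begin{align*}
36c_4\ \geq\ 10(c_3+c_5)+12c_4&+(6a_3+2a_2+6t_3+6t_2)\\
&+(6a_3^*+2a_2^*+6t_3^*+6t_2^*).
\end{align*}
By Lemma~\ref{top}, the last two expressions are at least $4z_5$ and $4z_5^*=4z_2$. By (\ref{cz}), $z_5+z_2=c_3+c_5-c_4$. Therefore
\[
36c_4\ \geq\ 14(c_3+c_5)+8c_4 ,
\]
which is (\ref{middle}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
There is nothing to prove for $d\leq 2$. For $d\geq3$ every vertex lies on at least $d$ edges, so $f_0<f_1$ and, by polarity, $f_{d-2}>f_{d-1}$. This settles $d\leq 4$. For $d=5$, (\ref{kalai}) gives $f_2\geq\min(f_1,f_3)$, which suffices. For $d=6$, Lemma~\ref{ends} gives
\[
f_0<f_1\leq f_2\ ;\quad f_3\geq f_4>f_5 ,
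\]
and the $f$-vector is unimodal whichever of $f_2,f_3$ is larger. For $d=7$ the same lemma gives $f_0<f_1\leq f_2$ and $f_4\geq f_5>f_6$, while $f_3\geq\min(f_2,f_4)$ by Theorem~\ref{seven}. Again the $f$-vector is unimodal.

For the converse we recall the known construction \cite{eckhoff,ziegler}. Let $d\geq 8$, put $m=\lfloor d/2\rfloor\geq4$, and let $Q$ be the cyclic $d$-polytope with $v$ vertices. There is a connected sum of $Q$ and $Q^*$ whose face numbers differ from $f_i(Q)+f_{d-1-i}(Q)$ by amounts bounded independently of $v$. Divide them by $v^m/m!$ and let $v\to\infty$. If $d=2m$, the entries $f_m$ and $f_{m+1}$ tend to $m+1$ and $\binom m2$. If $d=2m+1$, they tend to $2m+4$ and $\binom m2+2m+1$. In both cases the second limit is larger, and by symmetry it is also the limit of $f_{d-m-2}$. So for large $v$ we have $f_{d-m-2}>f_m<f_{m+1}$, with $d-m-2<m$.
\end{proof}

\end{document}
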